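# The integral hyperplane conjecture for toric complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** T.-J. Lee recently proved the Hosono–Lian–Yau hyperplane conjecture for Calabi–Yau hypersurfaces, over $\mathbb C$. We prove it for all Batyrev–Borisov complete intersections and refine it over $\mathbb Z$: the lattice of vanishing cycles, with its periods and intersection form, is the ambient $K$-theory of the mirror. For threefolds whose mirror has toric second cohomology, under a dimension condition that is automatic for hypersurfaces, we identify the whole lattice $H_3/\mathrm{tors}$. This proves Hosono's conjecture for them.

## 1. Introduction

### 1.1 Setting

Homology is integral unless stated otherwise. Let $M$ be a lattice of rank $n$ and $T=\operatorname{Hom}(M,\mathbb C^*)$. Let $P$ be the toric Deligne–Mumford stack of a projective simplicial fan $\Sigma_P$ in $M_{\mathbb R}$, with primitive ray generators $m_i$ and divisors $D_i$, $i\in I$. The $m_i$ need not generate $M$.

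Fix a nef partition $I=I_1\sqcup\dots\sqcup I_r$ with $r\le n$. This means that each $e_j=\sum_{i\in I_j}D_i$ is nef and Cartier on the coarse space. Let $\nabla_j$ be the polytope of $e_j$. Let $X\subset P$ be a general complete intersection of the $e_j$, with class $\mathcal O_X=\prod_j(1-\mathcal O(-e_j))\in K(P)$. The mirror is given by
$$f_j=a_{0j}+\sum_{i\in I_j}a_ix^{m_i},\qquad Y_j=\{f_j=0\}\subset T,\qquad Y=Y_1\cap\dots\cap Y_r .$$
The parameter $a$, with chosen logarithms, lies in a neighbourhood $\mathcal D$ of the large complex structure limit (§2). Let $Z$ be a smooth projective toric variety whose fan refines the normal fans of the Newton polytopes. Let $\bar Y$ be the closure of $Y$ in $Z$. The **vanishing lattice** $V$ is the image of the iterated boundary map
$$\partial:H_n(T,Y_1\cup\dots\cup Y_r)\to H_{n-r}(Y)\to H_{n-r}(\bar Y).$$

In $M\oplus\mathbb Z^r$ put $v_{0j}=(0,\mathbf e_j)$ and $v_i=(m_i,\mathbf e_j)$ for $i\in I_j$. Let $C$ be the cone they span. For a lattice point $c=(m,k)$ in the interior of $C$, put
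$$\omega_c=x^m\prod_j\frac{(k_j-1)!}{(-f_j)^{k_j}}\,\frac{dx}{x},\qquad \eta_c=\operatorname{Res}\omega_c\in H^{n-r}(\bar Y,\mathbb C).$$
For $c=\sum v_{0j}$ this is the holomorphic volume form. The Hosono–Lian–Yau series is
$$B_c=\sum_l\ \prod_{j}\Gamma(e_j-l_{0j})(-a_{0j})^{l_{0j}-e_j}\prod_{i\in I}\frac{a_i^{l_i+D_i}}{\Gamma(1+l_i+D_i)}\ \mathbf 1_l ,$$
where $\log(-a_{0j})=\log a_{0j}-\pi\mathrm i$. The sum is over rational $l$ satisfying
$$\sum_j l_{0j}v_{0j}+\sum_{i\in I} l_iv_i=-c,\qquad l_{0j}\in\mathbb Z_{<0},\qquad \{i\in I:l_i\notin\mathbb Z_{\ge0}\}\in\Sigma_P .$$
Here $\mathbf 1_l$ is the unit of the sector on which $\mathcal O(D_i)$ has character $\xi_i=e^{2\pi\mathrm il_i}$. We identify $K(P)_{\mathbb C}$ with the cohomology of the inertia stack by $\mathcal O(D_i)\mapsto\xi_ie^{2\pi\mathrm iD_i}$. We write $\chi_P$ for the Euler characteristic and $\bar E$ for the dual of $E$.

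### 1.2 Previous results

The hyperplane conjecture [HLY] says that the coefficients of $e_1\cdots e_r\cup B_c$ span exactly the periods. Hosono [Ho, Conjecture 2.2] conjectured an integral form for threefolds: $K(X)\cong H_3(\bar Y)$, compatibly with pairings and periods.

- Lian and Zhu [LZ] proved the hyperplane conjecture for hypersurfaces in $\mathbb P^n$. Lee [Lee] proved it for $r=1$ in general, over $\mathbb C$. He leaves complete intersections and integral structures open.
- For $r=1$, under a lattice generation hypothesis, Iritani [I1] realized the ambient $K$-classes and the point class by integral cycles. He also matched the ambient lattice with a lattice of vanishing cycles. Tropical constructions for ambient classes on hypersurfaces are in [AGIS, Ya].
- For $r>1$, Iritani [I1, Theorem 5.7], [I2] wrote central charges of ambient classes as integrals over cycles coming from the positive real locus. This passes from series to integrals, but does not describe all compact periods.
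- For toric Calabi–Yau stacks, Han [Han] matched line bundles with Lagrangian sections. He notes that the homology group he uses does not have the correct dimension.
- Doran and Morgan [DM] classified the possible integral structures for one-parameter families of mirror quintic type.

### 1.3 New results

Signs $\pm$ in formulas for intersection numbers depend only on dimensions.

**Theorem 1.** *For every nef partition and every interior lattice point $c$, the following hold.*

*(a) The coefficients of $e_1\cdots e_r\cup B_c$ span exactly the periods of $\eta_c$ over $H_{n-r}(\bar Y,\mathbb C)$. The cycles in $V_{\mathbb C}$ already give all these periods.*

*(b) There is a surjection $\zeta:K(P)\to V$, flat in $a$ and independent of $c$, with*
$$\int_{\zeta(E)}\eta_c=(2\pi\mathrm i)^{n-r}\chi_P(E\,\mathcal O_XB_c),\qquad \zeta(E)\cdot\zeta(E')=\pm\chi_P(\bar EE'\mathcal O_X).$$
*It induces an isomorphism $\mathcal O_X\cdot K(P)\cong V/\mathrm{tors}$.*

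*(c) Every class in $H_{n-r}(\bar Y)$ has periods $(2\pi\mathrm i)^{n-r}\chi_P(GB_c)$ for some $G$, independent of $c$, in the saturation of $\mathcal O_X\cdot K(P)$ in $K(P)$.*

Lee's theorem is the case $r=1$ of (a).

The vanishing lattice can be a proper sublattice: for the mirror quintic it has index $25$. The next theorem determines the whole lattice.

**Theorem 2.** *Let $n-r=3$, and let $\bar Y$ be the smooth Batyrev–Borisov model. Assume:*

- *(H1) $X$ is connected and has no stacky points, and the $D_i|_X$ generate $H^2(X)/\mathrm{tors}$.*
- *(H2) $\dim\sum_{j\in J}\nabla_j\ge|J|+2$ for every nonempty $J\subset\{1,\dots,r\}$.*

*Then $\zeta$ extends to a flat isomorphism*
$$\operatorname{mir}:K^0_{\rm top}(X)/\mathrm{tors}\ \xrightarrow{\ \sim\ }\ H_3(\bar Y)/\mathrm{tors}.$$
*It takes the Euler form to $\pm$ the intersection form, and*
$$\int_{\operatorname{mir}(G)}\eta_c=(2\pi\mathrm i)^3\int_X\operatorname{ch}(G)\,B_c\!\left(\tfrac{D}{2\pi\mathrm i}\right)\operatorname{td}(X).$$

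This is Hosono's conjecture, with $K(X)$ read as topological $K$-theory modulo torsion. Both hypotheses hold when $P$ is smooth and the $e_j$ are ample.

They also hold for every *favourable* Batyrev threefold, meaning one for which each $D_i\cap X$ is connected or empty. Indeed, (H2) is automatic for $r=1$. By the Lefschetz theorem quoted in §3 and by weights, $H^2(X)$ restricts to zero on the affine part of $X$. It is therefore generated by boundary components.

I do not determine the whole lattice without (H1) and (H2), or in other dimensions. There Theorem 1 determines the period lattice up to finite index.

Both theorems rest on Theorem 3 below, an integral mirror theorem for every toric Calabi–Yau stack given by a regular triangulation. It also yields a version of Theorem 1 in non-geometric phases, without any Calabi–Yau condition on $Y$ (Corollary 8).

**Borrowed ideas.** The skeleton in §3 is that of [FLTZ, RSTZ]. Contours attached to simplices appear in [MH]. The polarization argument in §5 adapts one in [Lee]. The cycles in §7 are analogues of the tropical 1-cycles of [RS].

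## 2. Triangulated cones

Let $\widetilde M$ be an oriented lattice of rank $d$, with dual $\widetilde N$. Let $v_1,\dots,v_\nu\in\widetilde M$ be distinct vectors spanning a $d$-dimensional cone $C$. Assume that some $\deg\in\widetilde N$ takes the value $1$ on all of them.

Let $\Sigma$ be a regular triangulation of $C$ with rays among the $v_i$. We identify cones with index sets, and $\sigma$ always denotes a maximal cone, positively oriented. A cone is *interior* if it is not contained in $\partial C$.

For $j\notin\sigma$ write $v_j=\sum_{i\in\sigma}n_{ij}v_i$, and put $q_{\sigma j}=a_j\prod_{i\in\sigma}a_i^{-n_{ij}}$. For a sufficiently small $q_0>0$ let
$$\mathcal D=\{\log a\in\mathbb C^\nu:\ |q_{\sigma j}|<q_0\text{ for all }\sigma\text{ and all }j\notin\sigma\}.$$
This set is convex, and it is nonempty by regularity. On $\mathbb T=\operatorname{Hom}(\widetilde M,\mathbb C^*)$ put
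$$y_i=a_ix^{v_i},\qquad F=\sum y_i,\qquad A=\{\operatorname{Re}F<0\}.$$

### Cycles

The cocharacter $\deg$ scales all the $y_i$. Extend a relative cycle $\gamma$ of $(\mathbb T,A)$ by the cone $[1,\infty)\cdot\partial\gamma$. Integrals of $x^ce^F\frac{dx}x$ over $\gamma$ are taken over this extension. They converge and depend only on the class of $\gamma$.

Suppose representatives $\gamma_\varrho$ of one class grow polynomially in $\varrho$, and $\operatorname{Re}F\le-\varrho/2$ on their boundaries. Then the conical part of the integral tends to $0$ as $\varrho\to\infty$.

Let $\iota$ be scaling by $e^{-\pi\mathrm i}$. The extensions of $\gamma$ and $\iota\gamma'$ meet in a compact set. Write $\langle\gamma,\gamma'\rangle$ for their intersection number.

### K-theory

Put $\lambda_\tau=\prod_{i\in\tau}(1-R_i^{-1})$ and
$$\mathcal K=\mathbb Z[R_1^{\pm1},\dots,R_\nu^{\pm1}]/(\lambda_\tau:\tau\notin\Sigma),\qquad \mathcal K^c=(\lambda_\tau:\tau\text{ interior})\subset\mathcal K .$$
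These are modules over $\Lambda=\mathbb Z[\widetilde N]$ through $z^\mu\mapsto\prod R_i^{\langle\mu,v_i\rangle}$. Put $K=\mathcal K\otimes_\Lambda\mathbb Z$ and $K^c=\mathcal K^c\otimes_\Lambda\mathbb Z$. By [BH1], $K$ is the Grothendieck ring of the toric stack of $\Sigma$. A bar inverts every $R_i$.

Let $\mathcal R_\tau=\mathbb Z[R_i^{\pm1}:i\in\tau]$. Define $g|_\tau$ by setting the other $R_i$ equal to $1$. The ring $\mathcal R_\sigma$ is free over $\Lambda$ of rank $\operatorname{vol}\sigma$. Let $\operatorname{pr}:\mathcal R_\sigma\to\Lambda$ delete the monomials outside $\Lambda$, and extend it over $\operatorname{Frac}\Lambda$. Define
$$\chi(g)=\sum_\sigma\operatorname{pr}\bigl(g|_\sigma/\lambda_\sigma\bigr).$$
This is Brion's formula [Br] for the equivariant Euler characteristic. For interior $\tau$, the element $\chi(\lambda_\tau R^k)$ is the Euler characteristic of a line bundle on the proper orbit closure of $\tau$. Hence $\chi(\mathcal K^c)\subset\Lambda$.

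### Gamma series

Near a point $\xi$ of the finite scheme $\operatorname{Spec}K_{\mathbb C}\subset(\mathbb C^*)^\nu$, write $R_i=\xi_ie^{2\pi\mathrm iD_i}$. Following [BH2, BH3], for $c\in\widetilde M$ put
$$\Gamma_c=\sum_l\prod_i\frac{a_i^{l_i+D_i}}{\Gamma(1+l_i+D_i)}.$$
The sum is over $l$ with $\sum l_iv_i=-c$, $e^{2\pi\mathrm il}=\xi$ and $\{i:l_i\notin\mathbb Z_{\ge0}\}\in\Sigma$.

The terms for which this last set lies in $\sigma$ are indexed by the integers $l_j\ge0$, $j\notin\sigma$. Since $\sum l_i$ is fixed, Stirling's formula bounds them by a constant times $\prod_{j\notin\sigma}(b|q_{\sigma j}|)^{l_j}$, with $b$ independent of $c$ (see [BH2, Lemma A.4]). So the series converges uniformly for small $D\in\mathbb C^\nu$. These holomorphic germs define an element $\Gamma_c\in K_{\mathbb C}$.

**Theorem 3.** *Over $\mathcal D$ there is a flat isomorphism $\gamma:K^c\to H_d(\mathbb T,A)$ such that, for all $c\in\widetilde M$,*
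$$\int_{\gamma(g)}x^ce^F\frac{dx}x=(2\pi\mathrm i)^d\chi(g\,\Gamma_c),\qquad\langle\gamma(g),\gamma(g')\rangle=\pm\chi(\bar gg').$$
*Moreover, $\chi:K\times K^c\to\mathbb Z$ is a perfect pairing of free abelian groups.*

We begin with the algebra. Let $\mathcal R_\bullet=\bigoplus_{\tau\in\Sigma}\mathcal R_\tau$, with $\tau$ in degree $|\tau|$ and signed restriction maps as differential. Let $\mathcal R^\circ_\bullet$ be its quotient by the non-interior terms.

**Lemma 4.** *(a) The map $g\mapsto(g|_\sigma)_\sigma$ identifies $\mathcal K^c$ with $H_d(\mathcal R_\bullet)$ and $\mathcal K$ with $H_d(\mathcal R_\bullet^\circ)$. There is no other homology.*

*(b) The map $h\mapsto\chi(h\,\cdot)$ is an isomorphism $\mathcal K\to\operatorname{Hom}_\Lambda(\mathcal K^c,\Lambda)$.*

*Proof.* (a) As groups, $\mathcal R_\tau=\bigoplus_{\rho\subset\tau}\lambda_\rho\mathcal R_\rho$ and $\mathcal K=\bigoplus_{\rho\in\Sigma}\lambda_\rho\mathcal R_\rho$. The ideal $\mathcal K^c$ is the sum over interior $\rho$.

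The $\rho$-summand of $\mathcal R_\bullet$ is $\lambda_\rho\mathcal R_\rho$ tensored with the augmented chain complex of the link of $\rho$. The link is a sphere if $\rho$ is interior, and a ball otherwise. In $\mathcal R^\circ_\bullet$ the ball is taken relative to its boundary. This proves (a).

(b) Over $\operatorname{Frac}\Lambda$, both $\mathcal K$ and $\mathcal K^c$ become $\prod_\sigma\mathcal R_\sigma\otimes\operatorname{Frac}\Lambda$. The pairing $\operatorname{pr}(gh)$ is perfect on $\mathcal R_\sigma$. So each functional is $\chi(h\,\cdot)$ for a unique rational tuple $h=(h_\sigma)$. Its values on $\lambda_\sigma\mathcal R_\sigma$ show that $h_\sigma\in\mathcal R_\sigma$.

Let $\tau=\sigma\cap\sigma'$ be an interior wall, with $\sigma=\tau\cup\{i\}$. Let $\mu\in\tau^\perp$ be primitive with $m=\langle\mu,v_i\rangle>0$. On $\sigma$ we have
$$\frac1{1-R_i^{-1}}=\frac{1+R_i^{-1}+\dots+R_i^{1-m}}{1-z^{-\mu}},$$
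and on $\sigma'$ the analogous identity holds with $-\mu$. Hence, for $k\in\mathbb Z^\tau$,
$$(1-z^{-\mu})\,\chi(h\lambda_\tau R^k)\equiv\operatorname{pr}_\tau\bigl((h_\sigma|_\tau-h_{\sigma'}|_\tau)R^k\bigr)\pmod{1-z^\mu}.$$
Here $\operatorname{pr}_\tau$ is the projection of $\mathcal R_\tau$ onto $\mathbb Z[\widetilde N/\mathbb Z\mu]$. The left side is $\equiv0$ for every $k$, so $h_\sigma|_\tau=h_{\sigma'}|_\tau$. By (a), $h\in\mathcal K$. ∎

## 3. The topology of $(\mathbb T,A)$

Fix $0<\varepsilon<1/\nu$. Call $i$ *dominant* at a point if $|y_i|>\varepsilon\max_j|y_j|$ there.

Each nonzero face $\theta$ of $C$ is a triangulated cone of the same kind, and its $q$'s are among those of $\Sigma$. So, after shrinking $q_0$, the results of this section apply to all faces as well.

**Lemma 5.** *For small $q_0$ the following hold.*

*(i) At each point of $\mathbb T$, the dominant indices form a cone of $\Sigma$.*

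*(ii) For each nonempty $\tau\in\Sigma$ there is $u_\tau\in\widetilde N_{\mathbb R}$ such that, at $\exp u_\tau$, we have $|y_i|=1$ for $i\in\tau$ and $|y_j|<\varepsilon$ for $j\notin\tau$.*

*(iii) No face polynomial $F_\theta=\sum_{v_i\in\theta}y_i$, $\theta\ne0$, has a critical point in $\mathbb T$.*

*Proof.* (i) Let $J$ be the dominant set. Write $\sum_{j\in J}v_j=\sum_{i\in\sigma}s_iv_i$ with $s_i\ge0$. Then $\sum s_i=|J|$ and
$$\prod_{j\in J}|y_j|=\prod_{i\in\sigma}|y_i|^{s_i}\prod_{j\in J\setminus\sigma}|q_{\sigma j}|.$$
If $q_0<\varepsilon^\nu$, this forces $J\subset\sigma$.

(ii) Choose $\sigma\supset\tau$. Set $|y_i|=1$ on $\tau$ and $|y_i|=\varepsilon/2$ on $\sigma\setminus\tau$. The other $|y_j|$ are $O(q_0)$.

(iii) Apply (i) to $\theta$ with a much smaller $\varepsilon$. In the logarithmic differential $\sum y_iv_i$, the dominant vectors are linearly independent and the other terms are negligible. ∎

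Put $A_i'=\{i\text{ dominant},\ y_i\notin\mathbb R_{>0}\}$ and $A'=\bigcup A_i'$. Outside $A'$ all dominant terms are positive, so $\operatorname{Re}F>0$. Thus $A\subset A'$. Let $\tilde A$ and $\tilde A'$ be the preimages in the universal cover $\tilde{\mathbb T}=\widetilde N_{\mathbb C}$. We let $z^\mu$ act on it by translation by $-2\pi\mathrm i\mu$.

**Proposition 6.** *We have $H_*(\tilde{\mathbb T},\tilde A)\cong H_*(\tilde{\mathbb T},\tilde A')\cong\mathcal K^c$, concentrated in degree $d$. This is a finitely generated projective $\Lambda$-module.*

*Proof.* **The second group.** Cover $\tilde A'$ by the convex open sets
$$A'_{i,k}=\{i\text{ dominant},\ -2\pi(k+1)<\arg y_i<-2\pi k\}.$$
By Lemma 5, the simplices of the nerve are the pairs $(\tau,k)$ with $\emptyset\neq\tau\in\Sigma$ and $k\in\mathbb Z^\tau$. Identify $(\tau,k)$ with $R^k\in\mathcal R_\tau$. The augmented chain complex of the nerve is then $\mathcal R_\bullet$. Lemma 4 gives the second isomorphism.

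**Surjectivity.** Let $\Delta=C\cap\{\deg=1\}$, with barycentric coordinates $b_i$ relative to $\Sigma$. Let $h:\Delta\to\widetilde N_{\mathbb R}$ be affine on the barycentric subdivision and send the barycentre of $\tau$ to $u_\tau$.

The functions $\log|y_j|$ are affine. So at $h(b)$ we have $\max|y_j|=1$, and $|y_j|<\varepsilon$ whenever $b_j=0$. Define
$$\mathcal S=\{(b,\vartheta)\in\Delta\times\widetilde N_{\mathbb R}:\ \arg a_i+\langle v_i,\vartheta\rangle\in\pi+2\pi\mathbb Z\text{ whenever }b_i>0\}.$$
The map $(b,\vartheta)\mapsto h(b)+\mathrm i\vartheta$ sends $\mathcal S$ into $\tilde A$.

Cover $\mathcal S$ by the open sets $\mathcal S_{i,k}=\{b_i>0,\ \arg y_i=-(2k+1)\pi\}$. This cover has the same nerve as before. Its nonempty intersections are contractible: slide $b$ to the barycentre of $\tau$, and an affine space remains.

The preimage of $A'_{i,k}$ lies in $\mathcal S_{i,k}$. So the composite from $\mathcal S$ through $\tilde A'$ to the nerve is a nerve map for $\mathcal S$. Hence $\mathcal S\to\tilde A'$ is a homotopy equivalence. It factors through $\tilde A$, so $H_*(\tilde{\mathbb T},\tilde A)\to\mathcal K^c$ is onto.

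**Injectivity.** By homogeneity, $A\simeq\{F+1=0\}$, and $F+1$ is nondegenerate by Lemma 5(iii). We use three classical facts about a nondegenerate hypersurface $H\subset\mathbb T$ with $d$-dimensional Newton polytope.

- The pair $(\mathbb T,H)$ is $(d-1)$-connected [Oka].
- $H$ has the homotopy type of a finite complex of dimension at most $d-1$ (Andreotti–Frankel).
- Up to sign, its Euler characteristic is the normalized volume of the polytope [Ko]. Here that volume is $\sum\operatorname{vol}\sigma$.

Thus $H_*(\tilde{\mathbb T},\tilde A)$ is computed by a finite free $\Lambda$-complex in degrees $0,\dots,d$ that is exact below $d$. Its homology is therefore projective of rank $\sum\operatorname{vol}\sigma$. This is also the rank of $\mathcal K^c$, so the surjection is injective. ∎

Tensoring with $\mathbb Z$ gives
$$H_*(A)\cong H_*(A'),\qquad H_d(\mathbb T,A)\cong K^c. \tag{1}$$
By Lemma 4(b), $\mathcal K$ is projective too, and $\chi:K\times K^c\to\mathbb Z$ is perfect.

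A fixed compact cycle has the same image in the nerve for all nearby $a$. So these identifications are flat. Increasing $\arg a_i$ by $2\pi$ shifts the label $k_i$, so its monodromy is multiplication by $R_i$.

## 4. Proof of Theorem 3

**Hankel cubes.** The functions $\log y_i$, $i\in\sigma$, are coordinates on $\tilde{\mathbb T}$. For $k\in\mathbb Z^\sigma$ let $h_{\sigma,k}$ be the product of the following paths, with $\varrho=d+1$. Start at $|y_i|=\varrho$, $\arg y_i=-(2k_i+1)\pi$. Go radially to $|y_i|=1$, turn counterclockwise by $2\pi$, and return radially to $|y_i|=\varrho$.

For small $q_0$ we have $\sum_{j\notin\sigma}|y_j|<1$ on this cube. On its boundary, therefore,
$$\operatorname{Re}\sum_{i\in\sigma}y_i+\sum_{j\notin\sigma}|y_j|<-1. \tag{2}$$
So the cube is a relative cycle. Its two $i$-th faces lie in $A'_{i,k_i}$ and $A'_{i,k_i-1}$. Hence its class in $\mathcal K^c$ is $\lambda_\sigma R^k$, up to a sign depending only on $d$. We normalize $\gamma$ so that $\gamma(\lambda_\sigma R^k)=h_{\sigma,k}$. These classes span $\mathcal K^c$ over $\operatorname{Frac}\Lambda$.

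**Periods.** For $\beta\in\widetilde M_{\mathbb C}$ let $\mathbb C_\beta$ be the $\Lambda$-module on which $z^\mu$ acts as $e^{-2\pi\mathrm i\langle\mu,\beta\rangle}$. Integration on $\tilde{\mathbb T}$ gives a $\Lambda$-linear map $\mathcal K^c\to\mathbb C_\beta$. By Lemma 4(b) and projectivity, there is a unique $H_\beta\in\mathcal K\otimes_\Lambda\mathbb C_\beta$ with
$$\int_{\gamma(g)}x^\beta e^F\frac{dx}x=(2\pi\mathrm i)^d\chi(gH_\beta).$$
It is holomorphic in $\beta$.

Take $g=\lambda_\sigma R^k$ and expand $\prod_{j\notin\sigma}e^{y_j}$ in powers. Termwise integration is justified by (2). In each term let $\varrho\to\infty$ and use Hankel's formula $\frac1{2\pi\mathrm i}\int y^{-l}e^y\frac{dy}y=1/\Gamma(1+l)$. This gives
$$\operatorname{pr}(R^kH_\beta|_\sigma)=\frac1{\operatorname{vol}\sigma}\sum_l e^{2\pi\mathrm i\,k\cdot l}\prod_i\frac{a_i^{l_i}}{\Gamma(1+l_i)},$$
summed over $l$ with $\sum l_iv_i=-\beta$ and $l_j\in\mathbb Z_{\ge0}$ for $j\notin\sigma$.

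Now $\operatorname{pr}$ is the average over the fibres of $\operatorname{Spec}(\mathcal R_\sigma)_{\mathbb C}\to\operatorname{Spec}\Lambda_{\mathbb C}$. Since $k$ is arbitrary, the value of $H_\beta$ at a point $R$ of such a fibre is
$$\sum_{l:\ e^{2\pi\mathrm il}=R}\ \prod_i\frac{a_i^{l_i}}{\Gamma(1+l_i)}, \tag{3}$$
with $l$ restricted as above.

For $\beta$ near $c$, the family $H_\beta$ is a holomorphic function on $\operatorname{Spec}\mathcal K_{\mathbb C}$ near the finite fibre $\operatorname{Spec}K_{\mathbb C}$. At a point $R=\xi e^{2\pi\mathrm iD}$ of the component of $\sigma$, we have $\beta=c-\sum D_iv_i$, and $\xi_j=1$, $D_j=0$ for $j\notin\sigma$. The terms of $\Gamma_c$ with $l_j<0$ for some $j\notin\sigma$ vanish there. The remaining terms give (3).

So the two functions agree pointwise. By Lemma 4(a), $\mathcal K_{\mathbb C}$ is reduced. They are therefore equal as germs, and $H_c=\Gamma_c$ in $K_{\mathbb C}$.

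**Intersections.** We show that
$$\sum_\mu\langle z^\mu\gamma(g),\gamma(g')\rangle z^\mu=\pm\chi(\bar gg'),$$
with intersections computed in $\tilde{\mathbb T}$. The sum is finite and both sides are sesquilinear over $\Lambda$. So it suffices to test Hankel cubes.

Let $\sigma\ne\sigma'$, and choose $i\in\sigma\setminus\sigma'$ and $j\in\sigma'\setminus\sigma$. Then $|y_i|>|y_j|$ on one extended cube, and the reverse holds on the other. Both sides vanish.

Let $\sigma=\sigma'$. By (2) we may replace $F$ by $\sum_{i\in\sigma}y_i$ and take $\varrho$ large. The intersection number is then a product of one-variable numbers. In one variable the ends of $h_k$ and $\iota h_0$ are linked only for $k=0,1$, with opposite signs. So both sides equal $\pm\operatorname{pr}(R^{k'-k}\bar\lambda_\sigma)$ for the cubes $h_{\sigma,k}$ and $h_{\sigma,k'}$.

Setting $z=1$ completes the proof. ∎

## 5. From exponential integrals to compact periods

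In this section $f_1,\dots,f_r$ are Laurent polynomials on $T$ with arbitrary fixed supports. We assume only that the sum of their Newton polytopes $\Delta_j$ has dimension $n\ge r$. Take
$$\widetilde M=M\oplus\mathbb Z^r,\qquad d=n+r,\qquad F=\sum t_jf_j .$$
Let $\Sigma$ be any regular triangulation and let $a\in\mathcal D$. Define $Z,\bar Y,V,\omega_c,\eta_c$ as in §1.1.

By Lemma 5(iii), the closures $\bar Y_j$ and the toric boundary $\partial Z$ form a normal crossing divisor. Along the toric divisor with primitive vector $u$, the form $\omega_c$ has order
$$\langle m,u\rangle-\sum_j k_j\min_{\Delta_j}u-1 .$$
This is nonnegative for interior $c$. So $\omega_c$ is holomorphic on $U=Z\setminus\bigcup\bar Y_j$, and $\int_\zeta\eta_c=(2\pi\mathrm i)^{-r}\int_{\operatorname{Tube}\zeta}\omega_c$.

The set $\{\operatorname{Re}F<0\}\subset T\times\mathbb C^r$ is a bundle of half-spaces over $T\setminus Y$. The Thom isomorphism therefore gives
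$$\operatorname{Th}:H_d(\mathbb T,A)\to H_d(T\times\mathbb C^r,\operatorname{Re}F<0)\cong H_d(T,T\setminus Y)\cong H_{n-r}(Y).$$

**Proposition 7.** *Let $c$ be interior, and choose the sign of $\operatorname{Th}$ suitably.*

*(a) $\int_\gamma x^ce^F\frac{dx}x=(2\pi\mathrm i)^r\int_{\operatorname{Th}\gamma}\eta_c$, and $\langle\gamma,\gamma'\rangle=\pm\operatorname{Th}\gamma\cdot\operatorname{Th}\gamma'$.*

*(b) The image of $\operatorname{Th}$ in $H_{n-r}(\bar Y)$ is $V$.*

*(c) $H_{n-r}(\bar Y,\mathbb Q)=V_{\mathbb Q}\oplus V_{\mathbb Q}^\perp$, and $\eta_c$ vanishes on $V_{\mathbb Q}^\perp$.*

*Proof.* (a) Since all $k_j\ge1$, the integrand is holomorphic on $T\times\mathbb C^r$. We may thus choose any representative there. Near a cycle $\zeta$ representing $\operatorname{Th}\gamma$, use $f_1,\dots,f_r$ as normal coordinates. For small $\epsilon$, take
$$\zeta\times\prod_j\Bigl(\{|f_j|\le\epsilon,\ t_j=0\}\cup\{|f_j|=\epsilon,\ t_j=-s/f_j,\ 0\le s\le\varrho\}\Bigr).$$
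The pieces with some $t_j=0$ contribute nothing. As $\varrho\to\infty$, the $t_j$-integral tends to $(k_j-1)!/(-f_j)^{k_j}$. What remains is the integral of $\omega_c$ over the tube.

For intersections, use instead the representative $\{t=-\bar f\}$ over a normal ball bundle on $\zeta$. Then $\iota\gamma'$ is $\{t=\bar f\}$ over $\zeta'$. Comparing the signs of $F$ shows that they meet only where $f=t=0$. There they are transverse in the normal directions.

(b) Put $W=T\times(S^1)^r$ and $g_j=\operatorname{Re}(t_jf_j)$ on $W$. The projection $\mathbb T\to W$ maps $A$ onto $\bigcup\{g_j<0\}$ with open convex fibres. So it is an equivalence of pairs. Consider
$$H_n\bigl(T,\textstyle\bigcup Y_j\bigr)\xrightarrow{\ \times(S^1)^r\ }H_d\bigl(W,\bigcup\{g_j\le0\}\bigr)\longleftarrow H_d\bigl(W,\bigcup\{g_j<0\}\bigr).$$
The first map is a Thom isomorphism. Indeed, $W\to T$ is proper, and the set where all $g_j>0$ is $(T\setminus\bigcup Y_j)\times(-1,1)^r$.

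Where several $g_j$ vanish, their differentials are independent. So the set where all $g_j\ge0$ is a manifold with corners, and a collar shows that the second map is an isomorphism.

Under these isomorphisms $\operatorname{Th}=\pm\partial$. To see this, note that both maps factor through excision to a tubular neighbourhood of $Y$ in which the $Y_j$ are coordinate hyperplanes. The Künneth formula reduces the comparison to a disc with coordinate $f$ and the segment $[0,1]$. There the circle $\{0\}\times S^1$ is pushed into $\{g<0\}$ as $f=-\epsilon\bar t$, which winds once around $f=0$.

(c) The map $\partial$ is a morphism of mixed Hodge structures, so $V_{\mathbb Q}$ is a sub-Hodge structure. Cycles in $Y$ miss an ample toric divisor, so $V_{\mathbb Q}$ is primitive. By the Hodge–Riemann relations, the intersection form is nondegenerate on it.

Poincaré duality for normal crossing pairs [HM, Theorem 2.4.5] gives a perfect pairing
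$$H_n(U,U\cap\partial Z;\mathbb Q)\times H_n\bigl(T,\textstyle\bigcup Y_j;\mathbb Q\bigr)\to\mathbb Q .$$
It exchanges Gysin and restriction sequences. Applying this $r$ times gives $\operatorname{Tube}(\zeta)\cdot\gamma=\pm\zeta\cdot\partial\gamma$.

So if $\zeta\perp V$, its tube is rationally homologous in $U$ to a cycle in $U\cap\partial Z$. That space has complex dimension less than $n$. The holomorphic $n$-form $\omega_c$ therefore integrates to zero over it. ∎

Combining this with Theorem 3 gives the following.

**Corollary 8 (all phases).** *For any supports as above, any regular triangulation and any interior $c$, the periods of $\eta_c$ over $V$ are exactly the functions $(2\pi\mathrm i)^n\chi(g\Gamma_c)$ with $g\in K^c$. The coefficients of $\Gamma_c$ span exactly the periods over $H_{n-r}(\bar Y,\mathbb C)$.*

## 6. Proof of Theorem 1

Let $\varphi_j$ be the convex integral $\Sigma_P$-piecewise linear function with $\varphi_j(m_i)=1$ for $i\in I_j$ and $\varphi_j(m_i)=0$ otherwise. Then
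$$C=\{(m,k):k_j\ge\varphi_j(m)\text{ for all }j\}.$$
Put $\delta=\{01,\dots,0r\}$. The subsets of $\delta\cup\tau$, for $\tau\in\Sigma_P$, form a regular triangulation $\Sigma$ of $C$. Its interior cones are those containing $\delta$.

So $\mathcal K^c=\lambda_\delta\mathcal K\cong\mathcal K$. By [BH1], $K=K(P)$ with $R_{0j}=\mathcal O(-e_j)$. Thus $E\mapsto\lambda_\delta E$ identifies $K(P)$ with $K^c$, and
$$\chi(\lambda_\delta E)=\chi_P(E),\qquad\bar\lambda_\delta=\mathcal O_X .$$

Let $c$ be interior and let $l$ index a term of $\Gamma_c$. Choose a maximal $\tau\in\Sigma_P$ such that $l_i\in\mathbb Z_{\ge0}$ for $i\in I\setminus\tau$. Let $\varphi_{j,\tau}$ be the linear extension of $\varphi_j|_\tau$. The integral functional $\ell=k_j-\varphi_{j,\tau}(m)$ is nonnegative on $C$, and
$$l_{0j}=-\ell(c)-\sum_{i\in I\setminus\tau}l_i\,\ell(v_i)\in\mathbb Z_{<0}.$$
So $\Gamma_c$ and $B_c$ have the same index set. The reflection formula reads
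$$\frac{a^s}{\Gamma(1+s)}=\frac{1-e^{2\pi\mathrm is}}{2\pi\mathrm i}\,\Gamma(-s)(-a)^s .$$
Taking $s=l_{0j}-e_j$ gives
$$\Gamma_c=(2\pi\mathrm i)^{-r}\,\mathcal O_XB_c. \tag{4}$$

Since $\mathcal O_X$ is $e_1\cdots e_r$ times a unit, (a) follows from Corollary 8.

For (b), put $\zeta(E)=\operatorname{Th}\gamma(\lambda_\delta E)$. Surjectivity and both formulas follow from Theorem 3, Proposition 7 and (4). The form on $V_{\mathbb Q}$ is nondegenerate and $\chi_P$ is perfect. Hence $\zeta(E)$ is torsion exactly when $E\mathcal O_X=0$.

For (c), let $\zeta_0$ be an integral class. Its orthogonal projection to $V_{\mathbb Q}$ is $\zeta(E)$ for some $E\in K(P)_{\mathbb Q}$, and has the same periods. Put $G=E\mathcal O_X$. For every $E'\in K(P)$ we have
$$\chi_P(\bar E'G)=\pm\zeta(E')\cdot\zeta_0\in\mathbb Z .$$
By perfectness, $G\in K(P)$. ∎

## 7. Proof of Theorem 2

A maximal projective crepant partial desingularization is smooth in codimension three [Ba]. So the Batyrev–Borisov threefold avoids the ambient singularities. We choose $Z$ by resolving only those. Let $i:X\to P$ be the inclusion.

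### Step 1. The rational identification

By (H1) and hard Lefschetz, $i^*K(P)_{\mathbb Q}=K^0_{\rm top}(X)_{\mathbb Q}$. By Theorem 1(b), $\zeta$ identifies this space with $V_{\mathbb Q}$, preserving the forms up to sign.

Batyrev and Borisov [BB] proved that $h^{p,q}(\bar Y)=h^{3-p,q}(X)$. Hence
$$b_3(\bar Y)=\sum_q h^{q,q}(X)\le\dim V_{\mathbb Q},$$
so $V_{\mathbb Q}=H_3(\bar Y,\mathbb Q)$.

We may therefore regard $H_3(\bar Y)/\mathrm{tors}$ as a lattice $\Pi\subset K^0_{\rm top}(X)_{\mathbb Q}$ containing $i^*K(P)$. The period formula holds on this whole space, by Theorem 1(b) and Riemann–Roch.

Both $\Pi$ and $K^0_{\rm top}(X)/\mathrm{tors}$ are unimodular, by Poincaré duality in homology and in $K$-theory. **It suffices to show that $\Pi$ contains $K^0_{\rm top}(X)/\mathrm{tors}$.**

### Step 2. A model for all cycles

Let $L_j$ be the line bundle on $Z$ of which $f_j$ is a section. Let $\mathbb V$ be the total space of $\bigoplus L_j^{-1}$. This is a smooth toric variety with torus $\mathbb T$, and its fan has support $C^\vee$. All the $y_i$ are regular on it. Define $A$, $A_i'$ and $A'$ in $\mathbb V$ by the same formulas as before. As in §5, $H_d(\mathbb V,A)\cong H_3(\bar Y)$.

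We claim that $H_*(A)\cong H_*(A')$ in $\mathbb V$. By Poincaré duality this says $H_c^*(A'\setminus A)=0$, which can be checked orbit by orbit. On an orbit, $F$ is a face polynomial $F_\theta$. If $\theta=0$, both sets are empty. Otherwise both are products of a torus with the corresponding sets for $\theta$, and (1) applies.

Put $A'_\tau=\bigcap_{i\in\tau}A'_i$, with $A'_\emptyset=\mathbb V$. Let
$$\mathcal C=\bigoplus_{\tau\in\Sigma}C_*(A'_\tau)$$
be the Mayer–Vietoris complex, with $C_q(A'_\tau)$ in degree $q+|\tau|$. It computes $H_*(\mathbb V,A')$, so $H_d(\mathcal C)=H_3(\bar Y)$. Let $\mathcal C^\circ$ be its quotient by the non-interior terms.

For interior $\tau$ we have $A'_\tau\subset\mathbb T$. The lift of $\mathcal C^\circ$ to $\tilde{\mathbb T}$ is quasi-isomorphic to $\mathcal R^\circ_\bullet$, whose homology is the projective module $\mathcal K$. Hence $H_d(\mathcal C^\circ)=K(P)$, and the monodromy of $\arg a_i$ is $R_i$. We obtain a map
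$$\kappa:H_3(\bar Y)\to K(P).$$

By construction, $\kappa(\zeta(E))=\lambda_\delta E=w\,i_*i^*E$, where $w=\prod_j(-\mathcal O(e_j))$ is a unit. The map $i_*$ is injective on $K^0_{\rm top}(X)_{\mathbb Q}$, since $i^*$ is rationally surjective. By Step 1,
$$\operatorname{im}\kappa=w\cdot i_*\Pi. \tag{5}$$

### Step 3. Curve classes

Let $I_X=\{i:D_i\cap X\ne\emptyset\}$ and
$$L=\Bigl\{l\in\mathbb Z^{I_X}:\sum l_im_i=0\Bigr\}\subset\mathbb Z^I .$$
Let $\mathcal C_1\subset\mathcal C$ consist of the terms with $\tau\subset\delta\cup\{i\}$ for some $i\in I_X$. Write $\mathcal C_1^\partial$ for its non-interior part, and put $\mathcal C_1^\circ=\mathcal C_1/\mathcal C_1^\partial$.

The space $A'_\delta$ is homotopy equivalent to the compact torus $S\subset T$. For $i\in I_j$, the space $A'_{\delta\cup i}$ is homotopy equivalent to the translated subtorus
$$S_i=\{\arg(a_ix^{m_i})=\arg a_{0j}\}\subset S .$$
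Its Poincaré dual is $m_i\in H^1(S)$. So there is an exact sequence
$$0\to\mathbb Z[S]\to H_d(\mathcal C_1^\circ)\to L\to0 .$$
A lift of $l$ is given by an $n$-chain in $S$ bounding $\sum l_iS_i$. Let $\alpha$ and $\alpha_l$ be the images in $K(P)$ of $[S]$ and of such a lift.

Turning $\arg a_i$ by $2\pi$ sweeps $S_i$ once across $S$. With a suitable orientation of $S$, this gives
$$(R_i-1)\alpha=0,\qquad(R_i-1)\alpha_l=l_i\alpha\qquad(i\in I). \tag{6}$$

We claim that $\alpha=\pm\mathcal O_{\rm pt}$, where pt is a non-stacky point. Since $\chi_P$ is perfect, the classes fixed by all $R_i$ form the dual of $K(P)/(R_i-1)_i=\mathbb Z$. So they are the multiples of $\mathcal O_{\rm pt}$, and we need only show that $\alpha$ is primitive.

Take $a_{0j}<0<a_i$. For interior $\tau$, intersecting $A'_\tau$ with $\{t_1,\dots,t_r>0\}$ preserves its homotopy type. So $H_d(\mathcal C^\circ)$ is $H_n$ of the pair $(A'_\delta,\bigcup_{i\in I}A'_{\delta\cup i})$ intersected with this set. In it, the locus where $x$ is positive is a closed submanifold of codimension $n$. This locus misses every $A'_{\delta\cup i}$ and meets $S$ once. So $\alpha$ is primitive.

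After a change of sign, (6) holds with $\alpha=\mathcal O_{\rm pt}$.

### Step 4. These classes lie in the image of $\kappa$

We show that the connecting map $H_d(\mathcal C_1^\circ)\to H_{d-1}(\mathcal C_1^\partial)$ is zero.

*A dimension bound.* Let $\tau$ index a term of $\mathcal C_1^\partial$, and put $d_\tau=\dim(C^\vee\cap\tau^\perp)$. We claim that
$$d_\tau+2|\tau|\ge2r+2. \tag{7}$$
Let $J=\{j:0j\notin\tau\}$, which is nonempty. The cone $C^\vee$ is the Cayley cone of $\nabla_1,\dots,\nabla_r$.

If $\tau\subset\delta$, then $|\tau|=r-|J|$ and $d_\tau=|J|+\dim\sum_{J}\nabla_j$. So (7) is (H2).

If $\tau$ contains $i\in I_X$, then $|\tau|=r-|J|+1$ and $d_\tau=|J|+\dim\sum_J\nabla_j^i$, where $\nabla^i_j$ is the polytope of $e_j|_{D_i}$. Here $\dim\sum_J\nabla_j^i\ge|J|$. Otherwise these $|J|$ linear systems on $D_i$ would come from a variety of dimension less than $|J|$, and $D_i\cap X$ would be empty. This proves (7).

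*The pieces in affine charts.* For a cone $\rho$ of the fan of $\mathbb V$, let $\mathbb V_\rho$ be its affine chart. The set $A'_\tau\cap\mathbb V_\rho$ depends only on $\rho\cap\tau^\perp$, so let $\rho\subset\tau^\perp$.

A one-parameter subgroup in the relative interior of $\rho$ fixes $y_i$ for $i\in\tau$. As its parameter tends to $0$, it does not increase any other $|y_j|$. So it retracts $A'_\tau\cap\mathbb V_\rho$ onto its intersection with the closed orbit. That intersection is homotopy equivalent to a disjoint union of tori of dimension $d-|\tau|-\dim\rho$. Thus the functor
$$\mathcal F_q(\rho)=H_q(A'_\tau\cap\mathbb V_\rho)$$
vanishes for $q>d-|\tau|-\dim\rho$.

*Čech homology.* The cones $\rho\subset\tau^\perp$ form a fan with convex support of dimension $d_\tau$. Two complexes compute the derived colimit of a covariant functor $\mathcal F$ on this fan:

- the Čech complex indexed by the maximal charts of $\mathbb V$;
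- the cellular complex whose term in degree $s$ is the sum of $\mathcal F(\rho)$ over the relatively interior cones of dimension $d_\tau-s$.

Indeed, both are exact in $\mathcal F$ and map naturally to the colimit. So it suffices to test the projective functor equal to $\mathbb Z$ on the cones containing a given $\rho_0$ and $0$ elsewhere. The first complex becomes the chain complex of a simplex. The second becomes the compactly supported cochain complex of an open $d_\tau$-cell. Both have homology $\mathbb Z$ in degree $s=0$ only.

Consequently,
$$\check H_s(\mathcal F_q)=0\qquad\text{for }q>d-|\tau|-d_\tau+s. \tag{8}$$

*Vanishing of the obstruction.* Replace each $C_*(A'_\tau)$ in $\mathcal C_1^\partial$ by its Čech resolution for the maximal charts of $\mathbb V$. Filter the resulting complex by $p=|\tau|+s$. By (7) and (8), its spectral sequence has
$$E^2_{p,q}=0\qquad\text{for }q>d+p-2r-2 .$$
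This includes every pair with $p\le r$ and $p+q=d-1$. So the part of $H_{d-1}(\mathcal C_1^\partial)$ of filtration at most $r$ is zero.

The connecting image of a class in $H_d(\mathcal C^\circ_1)$ is represented by chains in $\mathbb T$, placed in terms with $|\tau|\le r$. Since $\mathbb T$ lies in every chart, this cycle lifts to Čech degree $0$ in one fixed chart. It has filtration at most $r$, so its class is zero.

### Step 5. Conclusion

By (6), the classes $\mathcal O_{\rm pt}$ and $\alpha_l$ span an ideal $\mathfrak c\subset K(P)$. By Step 4 and (5), $\mathfrak c=w^{-1}\mathfrak c\subset i_*\Pi$.

Let $G\in K^0_{\rm top}(X)$. By (H1), after subtracting an element of $i^*K(P)\subset\Pi$ we may assume that $\operatorname{ch}_0G=\operatorname{ch}_1G=0$. Put
$$l_i=\int_XD_i\operatorname{ch}_2G=\chi_X\bigl((R_i-1)G\bigr)\in\mathbb Z .$$
Then $l\in L$, and $(R_i-1)\,i_*G=l_i\mathcal O_{\rm pt}$.

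By (6), $i_*G-\alpha_l$ is fixed by every $R_i$. So it is a rational multiple of $\mathcal O_{\rm pt}$. The multiple is $\chi_X(G)-\chi_P(\alpha_l)$, which is an integer. Hence $i_*G\in\mathfrak c$, and so $G\in\Pi$. By Step 1, this proves Theorem 2. ∎
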